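\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Rigidity for $\beta$-ensembles]{Local laws and rigidity for $\beta$-ensembles with H\"{o}lder continuous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the $\beta$-ensembles
\begin{equation*}
\frac{1}{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^{\beta}\,e^{-\frac{\beta N}{2}\sum_{j}V(\lambda_j)}\,d\lambda_1\cdots d\lambda_N
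\end{equation*}
on the real line or on a compact interval, where $\beta>0$ and $V$ is an arbitrary confining, locally H\"{o}lder continuous potential. Nothing is assumed about the equilibrium measure. We first bound the logarithmic potential of the fluctuations by $O(\log N)$, using its super-harmonicity away from the particles. We then deduce the local law on all scales, and show that the number of particles in every interval is predicted by the equilibrium measure up to $O((\log N)^2)$. This gives rigidity for multi-cut, critical and non-smooth potentials, up to the edges. Wherever $V$ is $C^4$ and the equilibrium measure is regular, we improve the error to the optimal order $O(\log N)$. Finally, for each $\beta\neq2$ and each $k$, we prove that the order $(\log N)^2$ is attained by a potential of class $C^k$.
\end{abstract}
\maketitle
{\small {\bf Keywords:} $\beta$-ensembles; Local law; Rigidity; Critical potentials; Super-harmonic functions; Maximum principle; Loop equations.}

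\section{Introduction}
\subsection{Local law and rigidity for general potentials}
In this paper, we investigate $N$ random particles $\lambda_1,\cdots,\lambda_N$ with the joint law
\begin{equation}\label{ens}
d\PP=\frac{1}{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^{\beta}\,e^{-\frac{\beta N}{2}\sum_{j}V(\lambda_j)}\,d\lambda_1\cdots d\lambda_N \qquad \text{on}\,\,\,\Sigma^N,
\end{equation}
where $\beta>0$, and $\Sigma$ is either $\R$ or a compact interval of positive length. Our standing hypothesis is:
\begin{itemize}
\item[(H)] $V:\Sigma\to\R$ is locally H\"{o}lder continuous with some exponent $0<\theta\leq1$. If $\Sigma=\R$, then also $\liminf_{|x|\to\infty}\frac{V(x)}{2\log|x|}>1$.
\end{itemize}

We recall the following facts from \cite[Chapter I]{ST}. Among probability measures on $\Sigma$, the energy
\begin{equation}\label{energy}
\iint\log\frac{1}{|x-y|}\,d\mu(x)d\mu(y)+\int V\,d\mu
\end{equation}
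has a unique minimizer $\mu_V$, called the equilibrium measure. It has no atoms, its support $S$ is compact, and $u(z):=\int\log|z-y|\,d\mu_V(y)$ is continuous in $\C$. For some constant $c_V$,
\begin{equation}\label{EL}
\zeta:=\frac{V}{2}-u-c_V\geq0 \quad \text{on}\,\,\Sigma, \qquad \zeta=0 \quad \text{on}\,\,S.
\end{equation}
These relations characterize $\mu_V$ among compactly supported probability measures of finite energy. One speaks of the one-cut case if $S$ is an interval, and of the multi-cut case otherwise. The potential is called critical if the density of $\mu_V$ vanishes inside $S$, or vanishes faster than a square root at an edge, or if $\zeta$ has a zero outside $S$. All these cases occur already for polynomial potentials (see \cite{DKM,DKMVZ}). Under (H) alone, $S$ may have infinitely many components.

We measure the deviation from equilibrium by the signed measure
\begin{equation*}
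\nu:=\xi-N\mu_V, \qquad \text{where}\quad \xi:=\sum_{j=1}^{N}\delta_{\lambda_j}.
\end{equation*}
Its logarithmic potential, Stieltjes transform and distribution function are
\begin{equation}\label{hGF}
h(z):=\int\log|z-x|\,d\nu(x), \quad G(z):=\int\frac{d\nu(x)}{x-z}, \quad F(E):=\nu\big((-\infty,E]\big).
\end{equation}
Thus $G=N(s_N-m_V)$, where $s_N(z):=\frac1N\sum_j\frac{1}{\lambda_j-z}$ and $m_V(z):=\int\frac{d\mu_V(x)}{x-z}$. A local law is an estimate for $s_N-m_V$ at points $z=E+i\eta$ with $\eta$ small. Rigidity means that $\sup|F|\leq N^{o(1)}$ with high probability, while independent particles would give the order $\sqrt N$.

For $\beta=1,2,4$, \eqref{ens} is the eigenvalue distribution of the invariant random matrix ensembles. For general $\beta$, it is the Gibbs measure of a log-gas at inverse temperature $\beta$ (see \cite{Fo}). Rigidity is the a priori estimate behind the proofs of universality in \cite{BEY1,BEY2,BEY3} and the mesoscopic central limit theorem in \cite{BL}. It is therefore a basic problem to decide for which potentials it holds.

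This problem has been studied by many authors. Bourgade, Erd\H{o}s and Yau \cite{BEY1,BEY2} proved rigidity in the bulk, with an error of $N^{\epsilon}$ particles, for real analytic, one-cut, non-critical potentials. In \cite{BEY3}, they reached the edges and lowered the regularity to $C^4$. Li \cite{Li} treated the bulk in the regular multi-cut case. In \cite{BMP}, Bourgade, Mody and Pain obtained the optimal local law and the optimal error $O(\log N)$ for real analytic, one-cut, non-critical potentials, and expressed the belief that smoothness should suffice. In such analytic one-cut settings, even the leading constant is known, see Claeys, Fahs, Lambert and Webb \cite{CFLW} and Bourgade, Lopatto and Zeitouni \cite{BLZ}. Peilen \cite{P} established local laws for the energy in the bulk down to the microscopic scale. When $\beta=2$ and $V$ is analytic, Riemann-Hilbert methods are available beyond the one-cut case (see \cite{CFWW,DKMVZ}). For general $\beta$ and critical potentials, Bekerman, Lebl\'{e} and Serfaty \cite{BLS} proved a central limit theorem for macroscopic test functions which satisfy certain linear constraints. The concentration inequalities of Ma\"{i}da and Maurel-Segala \cite{MM} need no information on $\mu_V$, but they control Lipschitz statistics only to the order $\sqrt{N\log N}$. As far as we know, rigidity for general $\beta$ has remained open for critical potentials, even polynomial ones, and for rough potentials.

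We will prove rigidity under (H) alone, for all $\beta>0$, and determine its exact order in this generality for $\beta\neq2$.

The proofs in \cite{BEY1,BEY2,BEY3,BMP,Li} invert a linearized loop equation, and this is where the assumptions on $\mu_V$ enter. We begin instead with the potential $h$. It is sub-harmonic outside $S$ and super-harmonic away from the particles. Moreover, each particle is likely to sit at a point where the potential of the others is almost maximal. Two applications of the maximum principle then give the following result (see Section 2).

\begin{thm}\label{Thm0}
Assume that $\beta>0$ and that $V$ satisfies \emph{(H)}. For every $D>0$, there is a constant $C$ such that, for all large $N$, the following estimates hold with probability at least $1-N^{-D}$:
\begin{align}
&h(z)\leq C\log N, &&\forall\,\,z\in\C, \label{0-1}\\
&h(z)\geq-C\log N, &&\forall\,\,z\in\C \,\,\text{with}\,\,\min_j|z-\lambda_j|\geq N^{-D}, \label{0-2}\\
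&N\zeta(\lambda_j)\leq C\log N, &&\forall\,\,j=1,\cdots,N. \label{0-3}
\end{align}
\end{thm}

\begin{rem}\label{rem0}
The order $\log N$ in \eqref{0-1} is attained by the Gaussian ensembles (see \cite{BLZ}). Both halves of our proof have antecedents. Blatt \cite{Bl} and Totik \cite{To} estimated the discrepancy of the zeros of a polynomial from an upper bound for the polynomial and a lower bound for its derivative at the zeros. Lemma \ref{lem-det} is a weighted form of their idea. Lemma \ref{lem-res} is a variant of the estimates for random weighted Lagrange polynomials that Ameur \cite{A1,A2} used to prove separation, and confinement as in \eqref{0-3}, for the planar Coulomb gas. A maximum principle for Coulomb gases in dimensions two and higher was developed by Thoma \cite{Th}.
\end{rem}

Since $h$ is harmonic off the real axis, a bound for $h$ controls its gradient and its conjugate function. This leads to our main theorem (see Section 3).

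\begin{thm}\label{Thm1}
Assume that $\beta>0$ and that $V$ satisfies \emph{(H)}. For every $D>0$, there is a constant $C$ such that, for all large $N$, with probability at least $1-N^{-D}$,
\begin{equation}\label{law}
|s_N(E+i\eta)-m_V(E+i\eta)|\leq\frac{C\log N}{N\eta}, \qquad \forall\,\,E\in\R,\,\,\eta\geq N^{-D},
\end{equation}
and
\begin{equation}\label{disc}
\sup_{E\in\R}|F(E)|\leq C(\log N)^2.
\end{equation}
\end{thm}

Define the classical locations by $\gamma_k:=\min\{x\,|\,\mu_V((-\infty,x])\geq\frac kN\}$ for $1\leq k\leq N$. Set $\gamma_k:=-\infty$ for $k<1$ and $\gamma_k:=+\infty$ for $k>N$. For the ordered particles $\lambda_{(1)}<\cdots<\lambda_{(N)}$, Theorems \ref{Thm0} and \ref{Thm1} have the following consequence.

\begin{cor}\label{Cor}
Under the assumptions of Theorem \ref{Thm1}, there is an integer $K\leq C(\log N)^2$ such that, with probability at least $1-N^{-D}$,
\begin{equation}\label{rig}
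\gamma_{k-K}<\lambda_{(k)}\leq\gamma_{k+K}, \qquad \forall\,\,k=1,\cdots,N.
\end{equation}
Let $b:=\max S$. Suppose further that, for some $a,c>0$, we have $\mu_V([b-r,b])\geq cr^{a}$ for small $r>0$, and $\zeta(x)\geq c\min\{1,(x-b)^a\}$ for $x\in\Sigma$, $x>b$. Then, with the same probability,
\begin{equation}\label{edge}
-C\left(\frac{(\log N)^2}{N}\right)^{\frac1a}\leq\lambda_{(N)}-b\leq C\left(\frac{\log N}{N}\right)^{\frac1a}.
\end{equation}
\end{cor}

\begin{rem}\label{rem1}
The exponents $a=\frac12$, $a=\frac32$ and $a=2k+\frac32$ with $k\geq1$ correspond to hard edges, regular soft edges and the critical edges of analytic potentials. On a compact interval, Lemmas \ref{lem-res} and \ref{lem-det} are non-asymptotic, have explicit constants, and involve $V$ only through its modulus of continuity. Hence they also apply when $\beta$ and $V$ depend on $N$.
\end{rem}

\subsection{The sharp order in regular and singular cases}
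Next we ask whether the square in \eqref{disc} is necessary. Let $\kappa(x):=\dist(x,\R\setminus S)$. We say that $V$ is \emph{regular on} a bounded open interval $I\subset\Sigma$, if $V\in C^4(I)$, the set $S\cap I$ has finitely many components, and $\mu_V$ has a density $\rho$ on $I$ such that
\begin{equation}\label{reg}
C^{-1}\sqrt{\kappa(x)}\leq\rho(x)\leq C\sqrt{\kappa(x)}, \qquad \forall\,\,x\in I.
\end{equation}
This covers the bulk and the square root edges, and imposes no condition outside $I$. Using the preceding results as a priori estimates in the loop equation, we remove one logarithm on such intervals.

\begin{thm}\label{Thm2}
Assume that $\beta>0$, and that $V$ satisfies \emph{(H)} and is regular on $I$. Let $J\subset I$ be a compact interval with endpoints in $S$. Then the following assertions hold for all large $N$.\\
\emph{(i)} For every $D>0$, there is a constant $C$, independent of $N$, such that
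\begin{equation}\label{opt}
\PP\Big(\sup_{E\in J}|F(E)|>C\log N\Big)\leq N^{-D}.
\end{equation}
If $S\subset I$, the supremum may be taken over $\R$.\\
\emph{(ii)} If $E\in J\cap S$, $0<\eta\leq(\log N)^{-2}$ and $N\eta\sqrt{\kappa(E)+\eta}\geq(\log N)^2$, then
\begin{equation}\label{optlaw}
\E\exp\Big(N\eta\,|s_N(E+i\eta)-m_V(E+i\eta)|\Big)\leq C,
\end{equation}
where $C$ is independent of $N$, $E$ and $\eta$.
\end{thm}

\begin{rem}\label{rem2}
If $S\subset I$ is an interval, then \eqref{opt} gives $|\lambda_{(k)}-\gamma_k|\leq C(\log N)N^{-\frac23}\hat k^{-\frac13}$ whenever $\hat k:=\min\{k,N+1-k\}\geq C\log N$. This is the rigidity estimate of \cite[Corollary 1.5]{BMP}. Theorem \ref{Thm2} extends it from analytic to $C^4$ potentials, to several cuts, and to the regular part of any critical potential. In the setting of \cite{BMP}, the local law proved there has better tails and a larger range of $\eta$ than \eqref{optlaw}.
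\end{rem}

On the other hand, without \eqref{reg}, no finite degree of smoothness improves Theorem \ref{Thm1}.

\begin{thm}\label{Thm3}
For every integer $k\geq1$, there is a potential $V\in C^k(\R)$ satisfying \emph{(H)}, with $S=[-1,1]$ and $\zeta>0$ outside $S$, which has the following property. For every $\beta\in(0,+\infty)\setminus\{2\}$, there is a $c>0$ such that, for all large $N$,
\begin{equation}\label{low1}
\sup_{E\in\R}|\E F(E)|\geq c(\log N)^2,
\end{equation}
\begin{equation}\label{low2}
\sup_{E\in\R,\,N^{-1/2}\leq\eta\leq1}N\eta\,|\E s_N(E+i\eta)-m_V(E+i\eta)|\geq c\log N.
\end{equation}
\end{thm}

\begin{rem}\label{rem3}
Since $|F|\leq N$ and $\eta|G|\leq2N$, Theorem \ref{Thm3} shows that both \eqref{law} and \eqref{disc} are of optimal order when $\beta\neq2$. We do not know whether this is so for $\beta=2$. Nor do we decide whether the order $\log N$ persists at the critical points of real analytic potentials.
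\end{rem}

The remaining sections are arranged in the following way. Theorem \ref{Thm0} is proved in Section 2. From it, we derive Theorem \ref{Thm1} and Corollary \ref{Cor} in Section 3. Section 4 contains the proof of Theorem \ref{Thm2}, and Section 5 that of Theorem \ref{Thm3}.

In what follows, $L:=\log N$. The letters $C$ and $c$ stand for positive constants, not necessarily the same at each occurrence. They are allowed to depend on $\beta$, $V$, $\Sigma$, $D$, $I$ and $J$, but never on $N$, $E$ or $\eta$.

\section{Bounds for the logarithmic potential}
In this section, we estimate the potential $h$ from both sides and prove Theorem \ref{Thm0}.

Assume that $\beta>0$ and that (H) holds. Let $P_j(z):=\prod_{i\neq j}(z-\lambda_i)$. Given the other particles, $\lambda_j$ has a density proportional to $|P_j|^{\beta}e^{-\frac{\beta N}{2}V}$ on $\Sigma$.

We first carry out the standard reduction to a compact interval. Let $\Sigma=\R$, so that $V(x)\geq2(1+\epsilon)\log(1+|x|)-C$ for some $\epsilon>0$. With $\Pi:=\prod_{i\neq j}(1+|\lambda_i|)$, we have $|P_j(x)|\leq(1+|x|)^N\Pi$. Since $\int_0^1\log|y-a|\,dy\geq\log(1+|a|)-C$ for all $a\in\R$, Jensen's inequality yields $\int_0^1|P_j|^\beta e^{-\frac{\beta N}{2}V}dy\geq e^{-CN}\Pi^\beta$. Therefore, if $R$ is fixed large enough, then for all large $N$,
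\begin{equation}\label{2-1}
\PP\Big(\max_j|\lambda_j|>R\Big)\leq Ne^{CN}\int_{|x|>R}(1+|x|)^{-\epsilon\beta N}dx\leq e^{-2N}.
\end{equation}
We may assume that $(-R,R)$ contains $S$, and also the interval $I$ in Theorem \ref{Thm2}. Conditioned on $\max_j|\lambda_j|\leq R$, the particles form the ensemble \eqref{ens} on $[-R,R]$, which has the same equilibrium measure. In view of \eqref{2-1}, $|F|\leq N$ and $\eta|G|\leq2N$, each of our results for $\R$ follows from the corresponding statement for $[-R,R]$.

For the rest of the paper, $\Sigma$ is a compact interval, and $|\Sigma|$ is its length. Let $\omega$ be the modulus of continuity of $V$, and fix $\delta>0$ such that
\begin{equation}\label{delta}
\delta\leq\min\{(4N)^{-4},|\Sigma|^2\}, \qquad N\omega(\sqrt\delta)\leq1.
\end{equation}

We will apply the maximum principle on the Riemann sphere. Recall that, by the inversion $z\mapsto\frac1z$, a function which is harmonic and bounded near $\infty$ extends harmonically to $\infty$. Our first application is a continuity estimate for $u$.

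\begin{lem}\label{lem-mod}
If $z,z'\in\C$ and $|z-z'|\leq\delta$, then $N|u(z)-u(z')|\leq1$.
\end{lem}
\begin{proof}
Let $x_0\in S$, and choose a closed interval $Y\subset\Sigma$ of length $\sqrt\delta$ containing $x_0$. Let $g_Y$ be the Green function of $\C\setminus Y$ with pole at $\infty$. The Green function of the complement of $[-1,1]$ satisfies
\begin{equation*}
2\cosh g_{[-1,1]}(z)=|z-1|+|z+1|\leq2+2\dist(z,[-1,1]).
\end{equation*}
By scaling, $g_Y(z)\leq2\delta^{\frac14}$ for $|z-x_0|\leq\delta$. The function $u-g_Y$ is continuous, and it is sub-harmonic outside $Y$, including at $\infty$. Hence its maximum is attained on $Y$, where $u\leq u(x_0)+\frac12\omega(\sqrt\delta)$ by \eqref{EL}. Thus we get from \eqref{delta} that, for any $a\in\C$ with $|a|\leq\delta$,
\begin{equation}\label{2-2}
u(x_0+a)-u(x_0)\leq\frac12\omega(\sqrt\delta)+2\delta^{\frac14}\leq\frac1N, \qquad \forall\,\,x_0\in S.
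\end{equation}
The continuous function $u(\cdot+a)-u$ is sub-harmonic outside $S$, including at $\infty$. By \eqref{2-2}, it is at most $\frac1N$ everywhere. Applying this with $a=\pm(z-z')$ finishes the proof.
\end{proof}

Now define
\begin{equation*}
h_j:=\log|P_j|-Nu=h-\log|\cdot-\lambda_j|, \qquad M_j:=\sup_{\C}h_j, \qquad M:=\sup_{\C}h.
\end{equation*}
Note that $h_j$ and $M_j$ do not depend on $\lambda_j$. Both $h$ and $h_j$ are upper semi-continuous in $\C$ and sub-harmonic outside $S$. At infinity, $h_j$ tends to $-\infty$, while $h$ is harmonic there with $h(\infty)=0$, because $\nu(\R)=0$. Consequently, both suprema are attained on $S$, and
\begin{equation}\label{2-3}
0\leq M\leq M_j+\log|\Sigma|.
\end{equation}

Suppose that $w\in\C$, $s\geq0$ and $h_j(w)\geq M_j-s$. By Lemma \ref{lem-mod}, we have $|P_j(z)|\leq e^{s+1}|P_j(w)|$ for $|z-w|\leq\delta$. The Schwarz lemma then gives $|P_j(z)-P_j(w)|\leq(e^{s+1}+1)|P_j(w)|\frac{|z-w|}{\delta}$ in this disc. Since $e+1<4$, we arrive at
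\begin{equation}\label{2-4}
|P_j(z)|\geq\frac12|P_j(w)|, \qquad \forall\,\,|z-w|\leq\frac{\delta}{8}e^{-s}.
\end{equation}

The following random variable measures how far the particles are from maximizing the functions $h_j$:
\begin{equation}\label{X}
X:=\max_{1\leq j\leq N}\Big(M_j-h_j(\lambda_j)+N\zeta(\lambda_j)\Big).
\end{equation}
It is nonnegative, and it is finite when the particles are distinct. For use in Section 4, we estimate it under the tilted laws
\begin{equation*}
d\PP_g:=\frac{e^{\int g\,d\nu}}{\E\, e^{\int g\,d\nu}}\,d\PP,
\end{equation*}
where $g$ is a real continuous function on $\Sigma$. We write $\E_g$ for the corresponding expectation, and $\osc g:=\max g-\min g$.

\begin{lem}\label{lem-res}
For every $t\geq0$, we have
\begin{equation}\label{2-5}
\PP_g(X>2+t)\leq\frac{8N|\Sigma|}{\delta}\,e^{\osc g}\,e^{-\beta t}.
\end{equation}
\end{lem}
\begin{proof}
Fix $j$ and condition on the other particles. By \eqref{EL},
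\begin{equation*}
\Psi:=h_j-N\zeta=\log|P_j|-\frac N2V+Nc_V \qquad \text{on}\,\,\Sigma.
\end{equation*}
Hence the conditional density of $\lambda_j$ under $\PP_g$ is proportional to $e^{\beta\Psi+g}$. Take $w\in S$ with $h_j(w)=M_j$, so that $\Psi(w)=M_j$. From \eqref{2-4} with $s=0$ and \eqref{delta}, we infer that
\begin{equation*}
\Psi(x)\geq M_j-\log2-\frac12\geq M_j-2, \qquad \forall\,\,x\in\Sigma,\,\,|x-w|\leq\frac\delta8.
\end{equation*}
This set has length at least $\frac\delta8$, so $\int_\Sigma e^{\beta\Psi}dx\geq\frac\delta8e^{\beta(M_j-2)}$. On the other hand, the integral of $e^{\beta\Psi}$ over $\{\Psi<M_j-2-t\}$ is at most $|\Sigma|e^{\beta(M_j-2-t)}$. Taking the quotient and summing over $j$, we obtain \eqref{2-5}.
\end{proof}

The next lemma is deterministic. It is here that the super-harmonicity of $h$ is used.

\begin{lem}\label{lem-det}
Suppose that $\lambda_1,\cdots,\lambda_N\in\Sigma$ are distinct, and set
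\begin{equation}\label{Lambda}
\Lambda:=2X+\log\frac{|\Sigma|}{\delta}+4, \qquad r:=\frac\delta8e^{-X}.
\end{equation}
Then $0\leq M\leq\Lambda$, $\max_jN\zeta(\lambda_j)\leq X$, and
\begin{equation}\label{2-6}
M-\Lambda-\sum_{j=1}^N\log^+\frac{r}{|z-\lambda_j|}\leq h(z)\leq M, \qquad \forall\,\,z\in\C.
\end{equation}
\end{lem}
\begin{proof}
Both $M_j-h_j(\lambda_j)$ and $N\zeta(\lambda_j)$ are nonnegative, so each of them is at most $X$. We use \eqref{2-4} with $w=\lambda_j$ and $s=X$, together with Lemma \ref{lem-mod} and \eqref{2-3}. This gives
\begin{equation*}
h_j(z)\geq h_j(\lambda_j)-\log2-1\geq M-\log|\Sigma|-X-\log2-1
\end{equation*}
in the disc $B_j:=\{|z-\lambda_j|\leq r\}$. Since $4\log2+1<4$, it follows that
\begin{equation}\label{2-7}
h(z)\geq M-\Lambda-\log\frac{r}{|z-\lambda_j|}, \qquad \forall\,\,z\in B_j.
\end{equation}
Let $\Omega:=(\C\cup\{\infty\})\setminus\bigcup_jB_j$. The function $h$ is continuous on $\overline\Omega$. It is super-harmonic in $\Omega$, because $-\Delta h=2\pi N\mu_V\geq0$ there. By \eqref{2-7}, $h\geq M-\Lambda$ on $\partial\Omega$, and hence also in $\Omega$. Combined with \eqref{2-7}, this proves \eqref{2-6}. Evaluating at $\infty$, we get $0\geq M-\Lambda$.
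\end{proof}

From now on, we take $\delta:=N^{-A}$ with a fixed $A>\max\{4,\frac2\theta,D\}$. Then \eqref{delta} holds for all large $N$. By \eqref{2-5} and \eqref{Lambda}, we have, uniformly in $g$ with $\osc g\leq4$,
\begin{equation}\label{tail}
\PP_g(\Lambda>CL+t)\leq e^{-\frac{\beta t}{2}}, \quad \forall\,\,t\geq0, \qquad \text{and hence} \qquad \E_g\Lambda^2\leq CL^2.
\end{equation}
Choose $g=0$ and $t=\frac{2D}{\beta}L$. Since $r<N^{-D}$, the estimates \eqref{0-1}, \eqref{0-2} and \eqref{0-3} follow from Lemma \ref{lem-det}. Theorem \ref{Thm0} is thus proved.

\section{Local law and rigidity}
In this section, we pass from the potential $h$ to the functions $G$ and $F$, and prove Theorem \ref{Thm1} and Corollary \ref{Cor}. All estimates involving $\Lambda$ below hold for every configuration of distinct particles. Note that $\Lambda\geq4$.

We start with $G$. By the Poisson representation, every nonnegative harmonic function $v$ in the upper half-plane satisfies $|\nabla v(z)|\leq\frac{v(z)}{\im z}$. We apply this to $v=M-h$. Since $|\nabla h|=|G|$, and since $M-h\leq\Lambda$ for $\im z\geq\delta$ by \eqref{2-6}, we get
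\begin{equation}\label{3-1}
|G(E+i\eta)|\leq\frac\Lambda\eta, \qquad \forall\,\,E\in\R,\,\,\eta\geq\delta.
\end{equation}
Together with \eqref{tail}, this proves \eqref{law}.

We also need a bound for smooth statistics.

\begin{lem}\label{lem-smooth}
For any $f\in C^2(\Sigma)$ and $H\in C^4(\Sigma\times\Sigma)$,
\begin{equation}\label{3-2}
\left|\int f\,d\nu\right|\leq C\Lambda\|f\|_{C^2}, \qquad \left|\iint H\,d\nu\,d\nu\right|\leq C\Lambda^2\|H\|_{C^4}.
\end{equation}
\end{lem}
\begin{proof}
Extend $f$ to a function $\tilde f\in C^2(\C)$ with support in a fixed disc $B$ and $\|\tilde f\|_{C^2}\leq C\|f\|_{C^2}$. Then $\int f\,d\nu=\frac{1}{2\pi}\int_Bh\,\Delta\tilde f$. By Lemma \ref{lem-det}, $\int_B|h|\leq|B|\Lambda+\frac\pi2Nr^2\leq C\Lambda$. This gives the first estimate. Applying it in each variable gives the second.
\end{proof}

To estimate $F$, we smooth it with the Poisson kernel $k_\eta(x):=\frac1\pi\frac{\eta}{x^2+\eta^2}$. Set
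\begin{equation}\label{3-3}
f_{E,\eta}(x):=\frac12-\frac1\pi\arctan\frac{x-E}{\eta}, \qquad F_\eta(E):=\int f_{E,\eta}\,d\nu=(F\ast k_\eta)(E).
\end{equation}
Since $\partial_\eta f_{E,\eta}(x)=\frac1\pi\re\frac{1}{x-E-i\eta}$, we have, for $0<\ell\leq\eta_0$,
\begin{equation}\label{3-4}
F_\ell(E)=F_{\eta_0}(E)-\frac1\pi\int_\ell^{\eta_0}\re G(E+i\eta)\,d\eta.
\end{equation}
For each fixed $\eta_0>0$, Lemma \ref{lem-smooth} shows that
\begin{equation}\label{3-5}
\sup_{E\in\R}|F_{\eta_0}(E)|\leq C\Lambda.
\end{equation}
The error caused by smoothing is controlled by the following lemma.

\begin{lem}\label{lem-step}
For any $E\in\R$ and $\ell\geq\delta$,
\begin{equation}\label{3-6}
|F(E)-F_\ell(E)|\leq2\Lambda+2N\ell\,\im m_V(E+i\ell).
\end{equation}
\end{lem}
\begin{proof}
Let $q(t):=\mathbf 1_{\{t\leq0\}}-\frac12+\frac1\pi\arctan t+\frac1\pi\frac{t}{1+t^2}$. Then $q(0)=\frac12$, and $q(-t)=-q(t)$ for $t\neq0$. For $t=\cot\vartheta$ with $0<\vartheta<\frac\pi2$,
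\begin{equation*}
|q(t)|=\frac1\pi(\vartheta-\sin\vartheta\cos\vartheta)=\frac2\pi\int_0^\vartheta\sin^2\tau\,d\tau\leq\sin^2\vartheta.
\end{equation*}
Hence $|q(t)|\leq\frac{1}{1+t^2}$ on $\R$. We integrate $q\left(\frac{x-E}{\ell}\right)$ against $\nu$, and use $|\nu|\leq\nu+2N\mu_V$. With $z_0:=E+i\ell$, this yields
\begin{equation*}
\left|F(E)-F_\ell(E)+\frac\ell\pi\re G(z_0)\right|\leq\ell\,\im G(z_0)+2N\ell\,\im m_V(z_0).
\end{equation*}
Now \eqref{3-6} follows from \eqref{3-1}.
\end{proof}

We take $\ell=\delta$ and $\eta_0=1$. The inequality $\frac{t}{1+t}\leq\log(1+t)$ with $t=\frac{\delta^2}{(x-E)^2}$, together with Lemma \ref{lem-mod}, implies
\begin{equation*}
N\delta\,\im m_V(E+i\delta)\leq2N\big(u(E+i\delta)-u(E)\big)\leq2.
\end{equation*}
Therefore, \eqref{3-1} and \eqref{3-4}--\eqref{3-6} give
\begin{equation}\label{3-7}
\sup_{E\in\R}|F(E)|\leq\frac\Lambda\pi\log\frac1\delta+C\Lambda\leq C\Lambda L.
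\end{equation}
In view of \eqref{tail}, this proves \eqref{disc}, and the proof of Theorem \ref{Thm1} is complete.

\begin{proof}[Proof of Corollary \ref{Cor}]
We work on the event $\{\Lambda\leq CL\}$, on which \eqref{0-3} and \eqref{disc} hold. Let $K$ be the smallest integer larger than the right-hand side of \eqref{disc}. Since $\mu_V$ has no atoms, $N\mu_V((-\infty,\gamma_j])=j$ for $1\leq j\leq N$. Thus the number of particles in $(-\infty,\gamma_j]$ lies strictly between $j-K$ and $j+K$. Taking $j=k\pm K$ gives \eqref{rig}. Next, $\mu_V([\gamma_{N-K},b])=\frac KN$, so $b-\gamma_{N-K}\leq C\left(\frac KN\right)^{\frac1a}$. The lower bound in \eqref{edge} now follows from \eqref{rig}, and the upper bound from \eqref{0-3}.
\end{proof}

\section{Proof of Theorem \ref{Thm2}}
In this section, we combine the estimates of Sections 2 and 3 with the first loop equation. We follow the method of Johansson \cite{J}, in which exponential moments are computed from expectations under tilted laws. The same method leads from the local law to optimal rigidity in \cite{BMP}. Here it can be applied locally, because Lemma \ref{lem-smooth} already controls the contribution of the distant particles.

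For a smooth function $\psi$, write
\begin{equation*}
\psi[x,y]:=\frac{\psi(x)-\psi(y)}{x-y}=\int_0^1\psi'\big(\tau x+(1-\tau)y\big)\,d\tau.
\end{equation*}
In particular, $\|\psi[\cdot,\cdot]\|_{C^4}\leq C\|\psi\|_{C^5}$. We need the loop equation in the following form.

\begin{lem}\label{lem-loop}
Let $\psi$ be a smooth complex valued function, compactly supported in an open subset of the interior of $\Sigma$ on which $V$ is $C^1$. Define
\begin{equation}\label{Xi}
\Xi\psi(x):=\int\psi[x,y]\,d\mu_V(y)-\frac12V'(x)\psi(x).
\end{equation}
Then, for every real $g\in C^1(\Sigma)$,
\begin{align}\label{loop}
-\beta N\,\E_g\int\Xi\psi\,d\nu&=\Big(1-\frac\beta2\Big)\E_g\int\psi'\,d\xi+\E_g\int g'\psi\,d\xi\\
&\quad+\frac\beta2\,\E_g\iint\psi[x,y]\,d\nu(x)d\nu(y). \nonumber
\end{align}
\end{lem}
\begin{proof}
We may assume that $\psi$ is real. Let $p$ be the density of $\PP_g$. Since $\beta>0$, the function $\psi(\lambda_j)p$ is absolutely continuous in $\lambda_j$, and its derivative is integrable on $\Sigma^N$. The identity $\sum_j\int\partial_{\lambda_j}(\psi(\lambda_j)p)\,d\lambda=0$ reads
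\begin{equation*}
\E_g\left[\int\Big(\Big(1-\frac\beta2\Big)\psi'+g'\psi-\frac{\beta N}{2}V'\psi\Big)d\xi+\frac\beta2\iint\psi[x,y]\,d\xi\,d\xi\right]=0.
\end{equation*}
Next, we push $\mu_V$ forward by $x\mapsto x+\epsilon\psi(x)$ and differentiate \eqref{energy} at $\epsilon=0$. This gives $\iint\psi[x,y]\,d\mu_Vd\mu_V=\int V'\psi\,d\mu_V$. Substituting $\xi=N\mu_V+\nu$ in the terms which contain $V'$ and $\psi[x,y]$, we obtain \eqref{loop}.
\end{proof}

Now assume that $V$ is regular on $I$. For $E\in J\cap S$, put $\sigma(\eta):=\sqrt{\kappa(E)+\eta}$. There is an $\eta_0\in(0,1]$, independent of $E$, such that
\begin{equation}\label{4-1}
c\,\sigma(\eta)\leq\im m_V(E+i\eta)\leq C\sigma(\eta), \qquad \forall\,\,0<\eta\leq\eta_0.
\end{equation}
Indeed, the part of $\mu_V$ outside $I$ contributes at most $C\eta$. So the upper bound follows from \eqref{reg} and $\kappa(x)\leq\kappa(E)+|x-E|$. For the lower bound, observe that only finitely many components of $S$ meet $J$, and none of them is a point, because $\mu_V$ has no atoms. Choose $\eta_0<\dist(J,\partial I)$ so that all of them have length at least $4\eta_0$. If $E$ lies in the left half of its component, then $\kappa\geq\frac13(\kappa(E)+\eta)$ on $[E+\frac\eta2,E+\eta]$, and we integrate over this interval only. The other case is symmetric.

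The key estimate of this section is the following.

\begin{prop}\label{prop}
If $\eta_0$ is small enough, then the following holds for all large $N$. Let $E\in J\cap S$, let $0<\ell\leq\eta_0$ satisfy $N\ell\sigma(\ell)\geq L$, and let $g\in C^1(\Sigma)$ be real with
\begin{equation}\label{4-2}
\osc g\leq4, \qquad |g'(x)|\leq\frac{2\ell}{(x-E)^2+\ell^2}.
\end{equation}
Then, with $C$ independent of $\ell$ and $g$,
\begin{equation}\label{4-3}
|\E_gG(E+i\eta)|\leq C\left(\frac{L}{\sqrt\eta}+\frac1\eta+\frac{L^2}{N\eta^2\sigma(\eta)}\right), \qquad \forall\,\,\ell\leq\eta\leq\eta_0.
\end{equation}
\end{prop}
\begin{proof}
Note that $\ell\geq\frac cN\geq\delta$, so \eqref{3-1} applies at both $z:=E+i\eta$ and $z_0:=E+i\ell$. Fix $\chi\in C_c^\infty(I)$ with $0\leq\chi\leq1$ and $\chi=1$ in a neighborhood of $J$. We use Lemma \ref{lem-loop} with
\begin{equation*}
\psi(x):=\frac{\chi(x)}{x-z}=\frac{1}{x-z}-\psi_0(x).
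\end{equation*}
The function $\psi_0=\frac{1-\chi}{x-z}$ is bounded in $C^5(\Sigma)$, uniformly in $z$, and
\begin{equation}\label{4-4}
\psi[x,y]=-\frac{1}{(x-z)(y-z)}-\psi_0[x,y].
\end{equation}

Let $W:=\chi V'\in C^3(\Sigma)$, and let $Q$ be the Taylor polynomial of $W$ at $E$ of degree two. Then $|(W-Q)^{(j)}(x)|\leq C|x-E|^{3-j}\leq C|x-z|^{3-j}$ for $j=0,1,2$. Consequently,
\begin{equation*}
\frac{W(x)-Q(z)}{x-z}=\frac{W(x)-Q(x)}{x-z}+\frac{Q(x)-Q(z)}{x-z}
\end{equation*}
is bounded in $C^2(\Sigma)$, uniformly in $z$. From \eqref{Xi} and \eqref{4-4}, we deduce that
\begin{equation}\label{4-5}
\Xi\psi(x)=-\frac{m_V(z)+\frac12Q(z)}{x-z}+R_z(x), \qquad \|R_z\|_{C^2}\leq C.
\end{equation}
Since $Q$ has bounded real coefficients, $|\im Q(z)|\leq C\eta$. By \eqref{4-1} and $\sigma(\eta)\geq\sqrt\eta$, we may decrease $\eta_0$ so that
\begin{equation}\label{4-6}
\Big|m_V(z)+\frac12Q(z)\Big|\geq\im m_V(z)-C\eta\geq c\,\sigma(\eta).
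\end{equation}

We estimate the remaining terms in \eqref{loop} by \eqref{3-1}, \eqref{3-2}, \eqref{4-1}, \eqref{4-2} and \eqref{4-4}:
\begin{align*}
&\left|\int R_z\,d\nu\right|\leq C\Lambda, \qquad \left|\iint\psi[x,y]\,d\nu\,d\nu\right|\leq|G(z)|^2+C\Lambda^2\leq\frac{C\Lambda^2}{\eta^2},\\
&\left|\int\psi'\,d\xi\right|\leq\frac{N\im s_N(z)}{\eta}+CN\leq\frac{CN\sigma(\eta)}{\eta}+\frac{\Lambda}{\eta^2},\\
&\left|\int g'\psi\,d\xi\right|\leq\frac{2N\im s_N(z_0)}{\eta}\leq\frac C\eta\left(N\sigma(\ell)+\frac\Lambda\ell\right).
\end{align*}
Now we take expectations, using \eqref{tail} and $\frac L\ell\leq N\sigma(\ell)\leq N\sigma(\eta)$. Then \eqref{loop}, \eqref{4-5} and \eqref{4-6} yield
\begin{equation*}
\sigma(\eta)\,|\E_gG(z)|\leq C\left(L+\frac{\sigma(\eta)}{\eta}+\frac{L^2}{N\eta^2}\right),
\end{equation*}
which implies \eqref{4-3}.
\end{proof}

We prove the two assertions of Theorem \ref{Thm2} in turn.

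\emph{Assertion (i).} Let $E\in J\cap S$, and define $\ell$ by $N\ell\sigma(\ell)=L$. Then $\frac cN\leq\ell\leq\left(\frac LN\right)^{\frac23}\leq\eta_0$ for large $N$. For $|t|\leq1$, the function $g=tf_{E,\ell}$ satisfies \eqref{4-2}. By \eqref{3-4}, \eqref{3-5}, \eqref{tail} and \eqref{4-3},
\begin{equation*}
|\E_gF_\ell(E)|\leq CL+C\left(L+\log\frac1\ell+\frac{L^2}{N\ell\sigma(\ell)}\right)\leq CL.
\end{equation*}
Since $\E_gF_\ell(E)=\frac{d}{dt}\log\E\,e^{tF_\ell(E)}$, we conclude that $\E\,e^{\pm F_\ell(E)}\leq e^{CL}$. Moreover, $|F(E)-F_\ell(E)|\leq2\Lambda+CL$ by \eqref{3-6} and \eqref{4-1}. Markov's inequality and \eqref{tail} now give
\begin{equation}\label{4-7}
\PP\big(|F(E)|>CL\big)\leq N^{-D-2}, \qquad \forall\,\,E\in J\cap S.
\end{equation}

We apply \eqref{4-7} to the endpoints of $J$ and to all $\gamma_k\in J$. These are at most $N+2$ points, and they belong to $S$. The interval between two consecutive ones has $\mu_V$-measure at most $\frac1N$. Since the counting function of the particles is monotone, $\sup_J|F|$ exceeds the maximum of $|F|$ over these points by at most $1$. This proves \eqref{opt}. If $S\subset I$, we take $J=[\min S,\max S]$ and observe that $\sup_{\R}|F|=\sup_J|F|$.

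\emph{Assertion (ii).} Let $z=E+i\eta$ be as in the statement, and take $\ell=\eta$. For $|t|\leq2$, the functions $g=t\eta\re\frac{1}{x-z}$ and $g=t\eta\im\frac{1}{x-z}$ satisfy \eqref{4-2}. By \eqref{4-3} and the restrictions on $\eta$,
\begin{equation*}
\eta\,|\E_gG(z)|\leq C\left(L\sqrt\eta+1+\frac{L^2}{N\eta\sigma(\eta)}\right)\leq C.
\end{equation*}
Integrating in $t$ as before, we get $\E\,e^{\pm2\eta\re G(z)}\leq C$ and $\E\,e^{\pm2\eta\im G(z)}\leq C$. The Cauchy-Schwarz inequality yields $\E\,e^{\eta|G(z)|}\leq C$, which is \eqref{optlaw}. The proof of Theorem \ref{Thm2} is now complete.

\section{Proof of Theorem \ref{Thm3}}
In this section, we show that Theorem \ref{Thm1} is sharp for $\beta\neq2$. The equilibrium density in our example vanishes to different orders on the two sides of the origin.

Let $x_\pm:=\max\{\pm x,0\}$, and define the probability density
\begin{equation}\label{5-1}
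\rho(x):=c_k\,(1-x^2)_+^{k+1}\left(x_+^{k+1}+x_-^{k+2}\right)
\end{equation}
and the potential
\begin{equation}\label{5-2}
V(x):=2\int\log|x-y|\,\rho(y)\,dy+2(x^2-1)_+^{k+1}.
\end{equation}
Since $\rho\in C^k_c(\R)$, we have $V\in C^k(\R)$, and (H) holds. By the characterization \eqref{EL}, $d\mu_V=\rho\,dx$ and $\zeta=(x^2-1)_+^{k+1}$. As explained in Section 2, it suffices to consider the ensemble on $\Sigma=[-R,R]$ with $R$ large.

Fix $\Phi\in C_c^\infty((1,2))$ with $\int\Phi=1$, and set
\begin{equation}\label{5-3}
T:=\frac{L}{4(k+7)}, \qquad \phi(x):=\Phi\left(-\frac{\log|x|}{T}\right), \qquad f(x):=P.V.\int\frac{\phi(y)}{x-y}\,dy.
\end{equation}
The function $\phi$ is smooth, even, and supported in $\{e^{-2T}\leq|x|\leq e^{-T}\}$. Let $\psi:=\frac\phi\rho$ on this set, and $\psi:=0$ elsewhere. For $T\geq1$, we have $|\phi^{(j)}|\leq C|x|^{-j}$ and $|\psi^{(j)}|\leq C|x|^{-k-2-j}$ for $j\leq5$. Hence
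\begin{equation}\label{5-4}
\|\phi\|_{C^3}\leq Ce^{6T}\leq CN^{\frac14}, \qquad \|\psi\|_{C^5}\leq Ce^{2(k+7)T}=CN^{\frac12}.
\end{equation}
We will show that the mean of $\int f\,d\nu$ is of order $T$, while the total variation of $f$ is $O(T^{-1})$.

We first compute the mean. On the support of $\psi$, we have $\frac12V'(x)=P.V.\int\frac{\rho(y)}{x-y}dy$. Thus \eqref{Xi} gives $\Xi\psi=-f$. We apply Lemma \ref{lem-loop} with $g=0$, and write $\xi=N\mu_V+\nu$. From Lemma \ref{lem-smooth}, \eqref{tail} and \eqref{5-4}, we obtain
\begin{equation*}
\beta N\,\E\int f\,d\nu=\Big(1-\frac\beta2\Big)N\int\psi'\rho\,dx+O\big(N^{\frac12}L^2\big).
\end{equation*}
The even factor in \eqref{5-1} contributes an odd function to $\frac{\rho'}{\rho}$, whose integral against $\phi$ vanishes. Since $\int_0^\infty\phi(x)\frac{dx}{x}=T$, it follows that
\begin{equation*}
\int\psi'\rho\,dx=-\int\phi\,\frac{\rho'}{\rho}\,dx=-(k+1)T+(k+2)T=T.
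\end{equation*}
As $F$ has compact support, an integration by parts leads to
\begin{equation}\label{5-5}
-\int_{\R}f'(x)\,\E F(x)\,dx=\E\int f\,d\nu=\Big(\frac1\beta-\frac12\Big)T+o(1).
\end{equation}

Next, we estimate the variation of $f$. Write $\phi'(y)=\frac{w(\log|y|)}{y}$, where $w(s):=-\frac1T\Phi'\left(-\frac sT\right)$. For $x>0$, the substitution $y=xe^v$ gives
\begin{align*}
f'(x)&=P.V.\int_{\R}\frac{\phi'(y)}{x-y}\,dy=P.V.\int_0^{\infty}\frac{2w(\log y)}{x^2-y^2}\,dy\\
&=-\frac1x\int_0^{\infty}\frac{w(\log x+v)-w(\log x-v)}{\sinh v}\,dv.
\end{align*}
The function $f'$ is even, and $\|w'\|_{L^1}=\frac1T\|\Phi''\|_{L^1}$. Therefore,
\begin{equation}\label{5-6}
\|f'\|_{L^1(\R)}\leq2\|w'\|_{L^1(\R)}\int_0^\infty\frac{2v}{\sinh v}\,dv\leq\frac CT.
\end{equation}
If $\beta\neq2$, then \eqref{5-5} and \eqref{5-6} imply $\sup_E|\E F(E)|\geq cT^2$. This proves \eqref{low1}.

It remains to derive \eqref{low2}. We have $|f''|\leq C\|\phi\|_{C^3}$ on $[-2,2]$ and $|f''(x)|\leq C|x|^{-3}$ for $|x|\geq2$. So $\|f''\|_{L^1}\leq CN^{\frac14}$ by \eqref{5-4}, and for all $t\in\R$,
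\begin{equation*}
\|f'(\cdot+t)-f'\|_{L^1}\leq\min\big\{|t|\,\|f''\|_{L^1},\,2\|f'\|_{L^1}\big\}\leq CN^{\frac18}|t|^{\frac12}.
\end{equation*}
With $\ell:=N^{-\frac12}$, this yields $\|f'-f'\ast k_\ell\|_{L^1}\leq CN^{-\frac18}$. By \eqref{3-7} and \eqref{tail}, $\sup|\E F|\leq CL^2$. Hence \eqref{5-5} remains valid with $F_\ell=F\ast k_\ell$ in place of $F$. By \eqref{5-6}, there is an $E\in\R$ such that $|\E F_\ell(E)|\geq cL^2$. Using \eqref{3-4} and \eqref{3-5} with $\eta_0=1$, we find that, for large $N$,
\begin{equation*}
cL^2\leq\int_\ell^1|\E G(E+i\eta)|\,d\eta\leq\frac L2\,\sup_{\ell\leq\eta\leq1}\eta\,|\E G(E+i\eta)|.
\end{equation*}
This is \eqref{low2}, and the proof of Theorem \ref{Thm3} is finished.

\begin{thebibliography}{99}

\bibitem{A1} Y. Ameur, {\it Repulsion in low temperature $\beta$-ensembles}, Comm. Math. Phys., \textbf{359} (2018), 1079-1089.

\bibitem{A2} Y. Ameur, {\it A localization theorem for the planar Coulomb gas in an external field}, Electron. J. Probab., \textbf{26} (2021).

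\bibitem{BLS} F. Bekerman, T. Lebl\'{e} and S. Serfaty, {\it CLT for fluctuations of $\beta$-ensembles with general potential}, Electron. J. Probab., \textbf{23} (2018), arXiv: 1706.09663.

\bibitem{BL} F. Bekerman and A. Lodhia, {\it Mesoscopic central limit theorem for general $\beta$-ensembles}, Ann. Inst. H. Poincar\'{e} Probab. Statist., \textbf{54} (2018), 1917-1938.

\bibitem{Bl} H.-P. Blatt, {\it On the distribution of simple zeros of polynomials}, J. Approx. Theory, \textbf{69} (1992), 250-268.

\bibitem{BEY1} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, {\it Universality of general $\beta$-ensembles}, Duke Math. J., \textbf{163} (2014), 1127-1190.

\bibitem{BEY2} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, {\it Bulk universality of general $\beta$-ensembles with non-convex potential}, J. Math. Phys., \textbf{53} (2012), 095221.

\bibitem{BEY3} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, {\it Edge universality of beta ensembles}, Comm. Math. Phys., \textbf{332} (2014), 261-353.

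\bibitem{BLZ} P. Bourgade, P. Lopatto and O. Zeitouni, {\it Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices}, Geom. Funct. Anal., \textbf{35} (2025).

\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, {\it Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys., \textbf{390} (2022), 1017-1079.

\bibitem{CFWW} C. Charlier, B. Fahs, C. Webb and M. D. Wong, {\it Asymptotics of Hankel determinants with a multi-cut regular potential and Fisher-Hartwig singularities}, arXiv: 2111.08395.

\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert and C. Webb, {\it How much can the eigenvalues of a random Hermitian matrix fluctuate?}, Duke Math. J., \textbf{170} (2021), 2085-2235.

\bibitem{DKM} P. Deift, T. Kriecherbauer and K. T.-R. McLaughlin, {\it New results on the equilibrium measure for logarithmic potentials in the presence of an external field}, J. Approx. Theory, \textbf{95} (1998), 388-475.

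\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, {\it Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory}, Comm. Pure Appl. Math., \textbf{52} (1999), 1335-1425.

\bibitem{Fo} P. J. Forrester, {\it Log-Gases and Random Matrices}, London Mathematical Society Monographs, \textbf{34}, Princeton University Press, Princeton, 2010.

\bibitem{J} K. Johansson, {\it On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J., \textbf{91} (1998), 151-204.

\bibitem{Li} Y. Li, {\it Rigidity of eigenvalues for $\beta$ ensemble in multi-cut regime}, arXiv: 1611.06603.

\bibitem{MM} M. Ma\"{i}da and \'{E}. Maurel-Segala, {\it Free transport-entropy inequalities for non-convex potentials and application to concentration for random matrices}, Probab. Theory Related Fields, \textbf{159} (2014), 329-356.

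\bibitem{P} L. Peilen, {\it Local laws and a mesoscopic CLT for $\beta$-ensembles}, Comm. Pure Appl. Math., \textbf{77} (2024), arXiv: 2208.14940.

\bibitem{ST} E. B. Saff and V. Totik, {\it Logarithmic Potentials with External Fields}, Grundlehren der mathematischen Wissenschaften, \textbf{316}, Springer, Berlin, 1997.

\bibitem{Th} E. Thoma, {\it A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits}, preprint, 2025.

\bibitem{To} V. Totik, {\it Distribution of simple zeros of polynomials}, Acta Math., \textbf{170} (1993), 1-28.

\end{thebibliography}
\end{document}
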